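\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\FF{\mathcal F}
\def\HH{\mathcal H}
\def\KK{\mathcal K}
\def\LL{\mathcal L}
\def\TT{\mathcal T}
\newcommand{\ilm}{j_{!*}\mathcal L}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ke}{Ker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{Supp}

\title{Decomposition, intersection morphisms and supports of a nef class}
\author{Claude}
\date{Autonomous unpublished manuscript}

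\begin{document}

\begin{abstract}
We extend the decomposition theorem from morphisms to arbitrary real nef classes, which in general define no morphism. The graded pieces of the perverse filtration of such a class split canonically into summands indexed by numerically defined supports. Each summand satisfies Hard Lefschetz, the Hodge--Riemann relations and the bound given by the defect of semismallness. The result holds over any complex algebraic base, with coefficients in the intermediate extension of a polarized variation of Hodge structure. For constant coefficients, the decomposition extends to nef $(1,1)$-classes on compact K\"ahler manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g:X\to Y$ be a projective morphism between complex algebraic varieties, and $\ilm$ the intermediate extension to $X$ of a shifted polarized variation of Hodge structure (VHS). By the decomposition theorem \cite{BBD,Sa1,Sa2}, the perverse cohomology of $Rg_*\ilm$ splits according to supports in $Y$. El Zein, L\^e and Ye \cite[Theorem 1.1, Corollary 1.2]{ELY} state it in the following form. The summands are obtained from intersection morphisms, and each satisfies Hard Lefschetz. For $Y$ projective, they give an orthogonal decomposition of the graded pieces of the perverse filtration on $H^*(X,\ilm)$.

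This filtration depends only on the inverse image $\lambda$ of an ample class of $Y$ \cite{dCM2}, and its expression in terms of $\lambda$ makes sense for any nef class. We prove that the supports and the decomposition also exist for every real nef class. The class need not be semiample, big or rational, so there may be no variety $Y$. Precise statements are in subsection \ref{state} (Theorem \ref{P} and Corollary \ref{CP}).

The proof is by induction on the support of the coefficients. In the crucial case, a cohomology class which vanishes on all proper subvarieties defines a linear form on divisors. This form is non-negative on effective divisors and zero on $\lambda$. A count of sections forces it to vanish on every divisor along which the numerical dimension of $\lambda$ drops.

\subsubsection{Origin of the problem}
The decomposition theorem has been extended to semisimple coefficients and to K\"ahler morphisms \cite{Mo1,Mo2}. In these results a morphism is given.

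For a nef class, the linear algebra is known. Hard Lefschetz and the Hodge--Riemann relations on the whole graded space follow from the theory of nilpotent orbits \cite{CK,CKS}. Amini, Huh and Larson \cite{AHL} prove them for abstract Lefschetz modules, and analyze the indecomposable summands over an algebra generated by nef classes. Those summands are not attached to subvarieties; for a single class they are its Jordan blocks.

The relation with subvarieties has been studied through the kernels of Lefschetz operators. See \cite{dCM1,LZ,Hu} for classes which come from a morphism, and Hu--Xiao \cite{HX} and Hu \cite{Hu} for nef classes acting in degree two. The splitting by supports for a general nef class appears to be new, even for constant coefficients on a smooth projective variety.

\subsubsection{Hodge theory}
We use Saito's Hodge modules. In particular, the decomposition theorem for morphisms is an ingredient and is not proved again. The idea of obtaining a splitting from the polarization is taken from \cite{dCM2,ELY}. The linear form mentioned above is a relative of the movable curve class in the local Hodge index inequality of \cite{HX}.

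\subsubsection{Plan of the paper}
The introduction continues with the statements, including three lemmas on which the proof rests. Section \ref{proof} deduces the decomposition from these lemmas, which are proved in sections \ref{num} and \ref{hodge}. Section \ref{kahler} treats K\"ahler manifolds.

\subsection{Statements}\label{state}
Fix a projective morphism $f:X\to V$ of complex algebraic varieties and the class $\eta$ of an $f$-ample line bundle. The case where $V$ is a point is already of interest. Fix an $f$-nef class $\lambda\in\Pic(X)\otimes\R$. By Kleiman's criterion, $\lambda+\varepsilon\eta$ is $f$-ample for all $\varepsilon>0$, that is, a positive combination of $f$-ample line bundles.

Subvarieties are closed and irreducible. A \emph{complex} is an object of the bounded derived category of mixed Hodge modules on $X$. Morphisms are taken in this category, and Tate twists are omitted. A Hodge module is pure and polarizable unless it is called mixed. The basic example is $\ilm$, for a polarized rational VHS with quasi-unipotent local monodromy \cite{Sa2}.

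\subsubsection{The perverse filtration of $\lambda$}
For a pure complex $K$, set $\HH^k(K):=\pH^k(Rf_*K)\otimes\R$. The class $\lambda$ acts nilpotently on $\bigoplus_k\HH^k(K)$. Let $M$ be its monodromy filtration, characterized by $\lambda M_a\subset M_{a-2}$ and $\lambda^a:\Gr^M_a\simeq\Gr^M_{-a}$. The perverse filtration on $\HH^k(K)$ is $i\mapsto M_{i-k}\HH^k(K)$, with graded pieces
\begin{equation}
\TT^{i,j}(K):=\Gr^M_{-j}\HH^{i+j}(K),\qquad \TT(K):=\bigoplus_{i,j}\TT^{i,j}(K).
\end{equation}
These are semisimple real perverse sheaves on $V$. They are functorial in $K$, since a morphism commuting with $\lambda$ preserves $M$, and $\TT^{i,j}(K[1])=\TT^{i+1,j}(K)$. There are two kinds of operators:
\[
L:\TT^{i,j}\to\TT^{i,j+2},\qquad D:\TT^{i,j}\to\TT^{i+2,j}\quad(D\in\Pic(X)\otimes\R).
\]
The first is induced by $\lambda:M_a\to M_{a-2}$, and the second by $D:M_a\to M_a$. \emph{The second operator is zero for $D=\lambda$.}

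\subsubsection{Supports}
Let $Z\subset X$ be a subvariety, and $Z_v$ a general fibre of $Z\to f(Z)$. The numerical dimension $\nd(Z)$ is the largest $m$ such that $\lambda^m\eta^{\dim Z_v-m}\cdot Z_v>0$. Set
\[
\nu(Z):=\dim f(Z)+\nd(Z),\qquad \mu(Z):=(\dim f(Z),\nd(Z)).
\]
Pairs are ordered lexicographically, so that $Z'\subset Z$ implies $\mu(Z')\le\mu(Z)$ (section \ref{num}).

\begin{defn}
Consider the equivalence relation on subvarieties generated by $Z'\sim Z$ whenever $Z'\subset Z$ and $\mu(Z')=\mu(Z)$. An equivalence class $\sigma$ is called a \emph{$\lambda$-support}. We write $\nu(\sigma)$ and $\mu(\sigma)$ for the invariants of its members.

A set $\FF$ of subvarieties is \emph{saturated} if it is a union of $\lambda$-supports and contains all subvarieties of its members.
\end{defn}

The $\lambda$-supports replace the subvarieties of the missing variety $Y$, and $\nu$ is their dimension.

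\subsubsection{Intersection morphisms}
Let $K$ be pure of weight $w$ and $B\subset X$ closed. Let $G$ run through the pure complexes of weight $w$ supported in $B$, and define
\[
\Phi_B(K):=\sum_{G\to K}\im\bigl(\TT(G)\to\TT(K)\bigr),\qquad
\Psi_B(K):=\bigcap_{K\to G}\ke\bigl(\TT(K)\to\TT(G)\bigr).
\]
Thus $\Phi_B$ consists of the classes supported in $B$, and $\Psi_B$ of the classes vanishing on $B$. They are computed from $i_B^!K$ and $i_B^*K$ respectively (Lemma \ref{weight}). For a set $\FF$ of subvarieties, put $\Phi_\FF:=\sum_{Z\in\FF}\Phi_Z$ and $\Psi_\FF:=\bigcap_{Z\in\FF}\Psi_Z$. The \emph{intersection morphism} is the composite
\[
I_\FF:\Phi_\FF(K)\longrightarrow\TT(K)\longrightarrow\TT(K)/\Psi_\FF(K).
\]

\subsubsection{The splitting}

\begin{thm}\label{P}
For every $f$-nef real class $\lambda$, every saturated set $\FF$ and every pure complex $K$, the morphism $I_\FF$ is an isomorphism:
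\[
\TT(K)=\Phi_\FF(K)\oplus\Psi_\FF(K).
\]
\end{thm}

Let $e_K(Z)$ be the largest degree in which the stalk of $K$ at a general point of $Z$ has non-zero cohomology, with $e_K(Z)=-\infty$ if this stalk is zero.

\begin{cor}[Decomposition theorem for a nef class]\label{CP}
\

i) There is a unique decomposition, functorial in the pure complex $K$ and indexed by the $\lambda$-supports,
\begin{equation}\label{De}
\TT^{i,j}(K)=\bigoplus_\sigma\TT^{i,j}_\sigma(K),
\end{equation}
such that
\begin{enumerate}
\item[(a)] $\TT_\sigma(K)=0$ if $\supp K$ contains no member of $\sigma$;
\item[(b)] $\TT_\sigma(K)\subset\Phi_\sigma(K)$.
\end{enumerate}
For $\FF$ saturated, $\Phi_\FF=\bigoplus_{\sigma\subset\FF}\TT_\sigma$ and $\Psi_\FF=\bigoplus_{\sigma\not\subset\FF}\TT_\sigma$.

ii) Hard Lefschetz: let $K$ be a polarized Hodge module, for instance $\ilm$. For every $\sigma$ and all $i,j\ge0$,
\[
\eta^i:\TT_\sigma^{-i,*}(K)\xrightarrow{\sim}\TT_\sigma^{i,*}(K),\qquad
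L^j:\TT_\sigma^{*,-j}(K)\xrightarrow{\sim}\TT_\sigma^{*,j}(K).
\]
The decomposition is orthogonal, $\TT_\sigma^{-i,-j}(K)$ is dual to $\TT_\sigma^{i,j}(K)$, and each summand satisfies the Hodge--Riemann relations of Lemma \ref{HR}.

iii) If $K$ is a Hodge module and $\TT^{i,j}_\sigma(K)\neq0$, then some $Z\in\sigma$ satisfies
\[
|i|\le 2\dim Z-\nu(\sigma)+e_K(Z).
\]
If $V$ is a point, then also $|j|\le\nu(\sigma)$.

iv) Suppose that $f=h\circ g$, where $g:X\to Y$ is surjective with connected fibres and $h:Y\to V$ is projective, and that $\lambda$ is the inverse image of an $h$-ample line bundle. Then $Z\mapsto g(Z)$ identifies the $\lambda$-supports with the subvarieties of $Y$. If $\sigma$ corresponds to $S$, then
\[
\TT^{i,j}_\sigma(K)=\pH^j\bigl(Rh_*\,\pH^i(Rg_*K)_S\bigr)\otimes\R,
\]
where the index $S$ denotes the summand with strict support $S$.
\end{cor}

By iv), applied to a Stein factorization, the case $\lambda=0$ gives the decomposition of the perverse cohomology in \cite[Corollary 1.2]{ELY}. The case where $V$ is a point and $\lambda$ is semiample gives the orthogonal decomposition of the hypercohomology stated there.

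\begin{ex}
Let $X$ be a simple abelian surface with real multiplication, $V$ a point, and $\lambda\ne0$ a nef class with $\lambda^2=0$. Each point is a $\lambda$-support. There is one more, $\sigma$, formed by $X$ and all its curves. The space $\TT_\sigma^{i,j}(\Q_X[2])$ has dimension $\binom2{i+1}\binom2{j+1}$, as for the projection of a product of two elliptic curves. Yet $X$ maps onto no curve.
\end{ex}

\begin{rem}
The passage to graded pieces is necessary, already for morphisms. On a surface fibred over a curve, the cohomology class of a fibre is supported in a fibre and vanishes on all fibres.
\end{rem}

\subsubsection{Intersection forms}
Here is a consequence which involves only ordinary cohomology. Its second part extends Zariski's lemma on the components of a fibre to all nef classes and all codimensions.

\begin{cor}\label{forms}
Let $X$ be smooth, connected and projective of dimension $n$, let $V$ be a point, and let $\sigma$ be a $\lambda$-support. Set $s:=\nu(\sigma)$, and let $d$ be the largest dimension of a member of $\sigma$.

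i) If $Z\in\sigma$ and $\dim Z+d<n+s$, then $\lambda^s[Z]\in\lambda^{s+1}H^*(X,\R)$.

ii) Suppose $r:=2d-n-s\ge0$. Every real combination $z$ of classes of $d$-dimensional members of $\sigma$ satisfies
\[
(-1)^{n-d}\int_X z^2\lambda^s\eta^r\ge0,
\]
with equality if and only if $\lambda^sz\in\lambda^{s+1}H^*(X,\R)$.
\end{cor}

For example, take a curve of $\lambda$-degree zero whose class is not divisible by $\lambda$. By i), it is joined, by a chain of curves of $\lambda$-degree zero, to a divisor on which $\lambda$ is numerically trivial.

\subsection{K\"ahler manifolds}\label{introK}
In this subsection and in section \ref{kahler}, $X$ is a compact K\"ahler manifold and $\lambda\in H^{1,1}(X,\R)$ is nef. The $\lambda$-supports are defined as above, with analytic subvarieties, a K\"ahler class $\eta$, and $V$ a point.

Pure complexes are replaced by connected compact K\"ahler manifolds $Y$ mapping holomorphically to $X$. The support of $Y$ is its image, and
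\[
\TT^{i,j}(Y):=\Gr^M_{-j}H^{\dim Y+i+j}(Y,\R).
\]
For $B\subset X$ closed analytic, consider all maps $Y'\to Y$ with $Y'$ supported in $B$. Let $\Phi_B(Y)$ be the sum of the images of their Gysin maps on $\TT$, and $\Psi_B(Y)$ the common kernel of their pull-backs.

\begin{thm}\label{K}
Theorem \ref{P} and parts i) and ii) of Corollary \ref{CP} hold for the spaces $\TT(Y)$. Here functoriality refers to pull-backs, Gysin maps and cup products.
\end{thm}

In the K\"ahler case we treat only constant coefficients, and we do not prove the bound on $i$ in Corollary \ref{CP} iii). Our proof of that bound uses hyperplane sections.

\subsection{Vertical divisors}
We return to the algebraic setting. Three lemmas enter the proof, and the first is numerical.

\begin{lem}\label{vert}
Suppose $X$ irreducible and $V$ affine. Let $E$ be an effective Cartier divisor whose components $E_0$ all satisfy $\mu(E_0)<\mu(X)$. For every integer $m>0$ there is $t>0$ such that $t\lambda+\eta-mE$ is a positive combination of effective Cartier divisors in $\Pic(X)\otimes\R$.
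\end{lem}

Here and below, an effective divisor may be zero.

\subsection{Polarizations}\label{fibre}
Let $S\subset V$ be a subvariety. The summand with strict support $S$ of a semisimple perverse sheaf comes from a local system on a dense open subset of $S$. Its fibre at a general point $v\in S$ will be called the \emph{fibre along $S$} of the perverse sheaf. This operation is exact, and a very general $v$ serves for countably many sheaves at once.

Let $K$ be a polarized Hodge module. The fibres along $S$ of $\HH^k(K)$ and $\TT^{i,j}(K)$ are real Hodge structures; let $C$ be the Weil operator. The polarization gives perfect pairings $Q$ between the fibres of $\HH^{-k}$ and $\HH^k$. Divisor classes are self-adjoint, so $Q$ also pairs the fibres of $\TT^{-i,-j}$ and $\TT^{i,j}$ perfectly. For $i,a\ge0$, an element $x$ of the fibre of $\TT^{-i,-a}$ is \emph{primitive} if $\eta^{i+1}x=L^{a+1}x=0$.

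\begin{lem}\label{HR}
For $i\geq 0$, the morphism $\eta^i:\TT^{-i,*}(K)\to\TT^{i,*}(K)$ is an isomorphism. On the primitive elements of bidegree $(-i,-a)$, the form
\[
\|x\|^2:=\pm Q(Cx,L^a\eta^ix)
\]
is positive definite, with a sign depending only on $i+a$, the weight of $K$ and $\dim S$.
\end{lem}

\begin{lem}\label{div}
Suppose $X$ irreducible. Let $K$ be a polarized Hodge module of weight $w$ with strict support $X$, and $D$ an effective Cartier divisor. There are a polarized Hodge module $G_D$ of weight $w-1$, supported in $D$, and a morphism $\rho_D:K\to G_D[1]$ with the following properties.

i) $\Psi_D(K)=\ke\TT(\rho_D)$.

ii) On the underlying complexes of sheaves, $c_1(D):K\to K[2]$ equals $\pm{}^t\!\rho_D\circ\rho_D$, where the transpose is taken for the polarizations. Hence, on the fibres of $\HH$ and of $\TT$,
\begin{equation}\label{adj}
Q(x,Dy)=\pm Q(\rho_Dx,\rho_Dy).
\end{equation}
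The signs do not depend on $D$.
\end{lem}

\section{Proof of the decomposition theorem}\label{proof}

\emph{In this section we assume Lemmas \ref{vert}, \ref{HR} and \ref{div}.}

\subsection{Weights}
We use the following facts from \cite[\S4.5]{Sa2}. Inverse images preserve the condition ``weights $\le w$'', and proper direct images preserve purity. A pure complex is a direct sum of shifted Hodge modules with strict support. There is no non-zero morphism from a complex of weights $<w$ to one of weights $\ge w$. The next lemma is the usual weight truncation (compare \cite{Bo}).

\begin{lem}\label{weight}
Let $K$ be pure of weight $w$ and $B\subset X$ closed. There are morphisms $K_B\to K\to K^B$, with $K_B$ and $K^B$ pure of weight $w$ and supported in $B\cap\supp K$, such that:
\begin{itemize}
\item every morphism to $K$ from a complex of weights $\le w$ supported in $B$ factors through $K_B$;
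\item every morphism from $K$ to a complex of weights $\ge w$ supported in $B$ factors through $K^B$.
\end{itemize}
These properties persist after restriction to an open subset.
\end{lem}

\begin{proof}
We may replace $B$ by $B\cap\supp K$. Represent $i_B^*K$, which has weights $\le w$, by a bounded complex $A^\bullet$ of mixed Hodge modules. The $W_{w+p-1}A^p$ form a subcomplex of weights $<w$. Since $\Gr^W$ is exact, the quotient is pure of weight $w$. Let $K^B$ be its direct image on $X$. The factorization follows from adjunction and the vanishing just recalled, and this argument applies on any open subset. Define $K_B$ by duality.
\end{proof}

Thus $\Phi_B(K)$ is the image of $\TT(K_B)$, and $\Psi_B(K)$ is the kernel of $\TT(K)\to\TT(K^B)$. We record the consequences.

\begin{enumerate}
\item $\Phi_B$ and $\Psi_B$ are subfunctors of $\TT$, stable under divisor classes and compatible with restriction to open subsets of $V$. Every natural endomorphism of $\TT$ preserves them.
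\item $\Phi_B(K)$ and $\Psi_B(K)$ depend only on $B\cap\supp K$. By the decomposition by strict support, $\Phi_{B\cup B'}=\Phi_B+\Phi_{B'}$ and $\Psi_{B\cup B'}=\Psi_B\cap\Psi_{B'}$.
\item $\Psi_B(\D K)$ is the annihilator of $\Phi_B(K)$, where $\D$ is Verdier duality.
\item $\Phi_B(K)$ and $\Psi_B(K)$ are stable under the action of $\mathfrak{sl}_2$ defined by $L$ and the index $j$, since graded morphisms commuting with $L$ are equivariant.
\end{enumerate}

\subsection{Proof of Theorem \ref{P}}
For a Hodge module $K$ with strict support $Z$, set
\[
\Psi^\circ(K):=\bigcap_{B'\subsetneq Z\ \text{closed}}\Psi_{B'}(K).
\]
We reduce the theorem to the following statement.

\begin{prop}\label{cru}
Let $K$ be a Hodge module with strict support $Z$. Let $B\subset Z$ be a closed subset whose components $Z'$ all satisfy $\mu(Z')<\mu(Z)$. Then $\Phi_B(K)\cap\Psi^\circ(K)=0$.
\end{prop}

Let $\FF$ be saturated, and suppose that the subfunctor $R:=\Phi_\FF\cap\Psi_\FF$ is non-zero. Choose a Hodge module $K$ with strict support $Z$ such that $R(K)\neq0$, with $Z$ minimal. Then $Z\notin\FF$, because $\Psi_Z(K)=0$. For $B'\subsetneq Z$, minimality gives $R(K^{B'})=0$. Hence $R(K)\subset\Psi^\circ(K)$.

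Since $\TT(K)$ has finite length, (2) gives $\Phi_\FF(K)=\Phi_B(K)$, where $B\subset Z$ is a finite union of members of $\FF$. None of these is equivalent to $Z$, so each has smaller $\mu$. The proposition gives $R(K)=0$, a contradiction.

Therefore $\Phi_\FF\cap\Psi_\FF=0$ on all pure complexes. Applying this to $\D K$ and using (3), we obtain $\Phi_\FF(K)+\Psi_\FF(K)=\TT(K)$. \qed

\subsection{The crucial case}
We prove Proposition \ref{cru}. By (1), we may suppose $V$ affine. We may also suppose $X=Z$.

\subsubsection{Reduction to a divisor}
Let $\pi:X'\to X$ be the blow-up of $B$, and $E$ its exceptional Cartier divisor. Equip $X'$ with the morphism $f\pi$ and the class $\pi^*\lambda$. A subvariety of $X'$ has the same $\mu$ as its image (section \ref{num}), so $E$ satisfies the hypothesis of Lemma \ref{vert}.

Let $K'$ be the Hodge module with strict support $X'$ which agrees generically with $K$. Then $K$ is a direct summand of $R\pi_*K'$, which gives an injection $\TT(K)\to\TT(R\pi_*K')=\TT(K')$.

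This injection sends $\Psi^\circ(K)$ into $\Psi^\circ(K')$. Indeed, $R\pi_*$ sends a pure complex supported in a proper closed subset to a complex of the same kind. It also sends $\Phi_B(K)$ into $\Phi_E(K')$. Indeed, the adjoint $\pi^*K_B\to K'$ of $K_B\to R\pi_*K'$ factors through $K'_E$ by Lemma \ref{weight}.

We may therefore suppose that $B=E$ is an effective Cartier divisor on $X$. We choose a relatively ample class $\eta$ on this new $X$, and a polarization of $K$.

\subsubsection{A primitive element}
Suppose that $R:=\Phi_E(K)\cap\Psi^\circ(K)$ is non-zero. Represent a positive multiple of $\eta$ by an effective Cartier divisor. For each $m$, fix an expression as in Lemma \ref{vert}. Together with $E$, this involves countably many divisors $D$. Choose $S\subset V$ such that $R$ has a non-zero fibre along $S$, and take all fibres at a point of $S$ which is general for $K$ and for all these $G_D$.

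By (4), the fibre of $R$ contains an element $u\neq0$ of bidegree $(i,-a)$, with $a\ge0$ and $L^{a+1}u=0$. As $u\in\Psi^\circ(K)$, we have $\rho_Du=0$ for all our divisors $D$. In particular $\eta u=0$, by Lemma \ref{div}. By Lemma \ref{HR}, we get $i\ge0$ and
\[
u=\eta^ix,\qquad x\neq0\text{ primitive of bidegree }(-i,-a).
\]
It suffices to prove
\begin{equation}\label{goal}
\rho_Ex=0.
\end{equation}
Indeed, $Cx$ then lies in $\Psi_E(K)$, which is orthogonal to $L^au\in\Phi_E(K)$ by (3). This gives $\|x\|^2=0$, a contradiction.

If $i=0$, then $x=u$ and \eqref{goal} holds. Suppose $i\ge1$.

\subsubsection{Polarization}
Consider the linear form on $\Pic(X)\otimes\R$
\[
q(D):=\pm Q(Cx,L^a\eta^{i-1}Dx).
\]
Let $D$ be one of our effective divisors. The element $\rho_Dx$ has bidegree $(-(i-1),-a)$ in $\TT(G_D)$. It is primitive, because $L^{a+1}x=0$ and $\eta^i\rho_Dx=\rho_Du=0$. By \eqref{adj} and Lemma \ref{HR}, one choice of the sign of $q$ gives, for all these $D$,
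\[
q(D)=\|\rho_Dx\|^2\ge0.
\]
Moreover $q(\lambda)=0$, since $\lambda$ induces the zero operator of bidegree $(2,0)$. Lemma \ref{vert} now gives, for every $m>0$ and some $t$,
\[
0\le q(t\lambda+\eta-mE)=q(\eta)-m\|\rho_Ex\|^2.
\]
Letting $m$ tend to infinity proves \eqref{goal}, and hence the proposition. \qed

\subsection{Proof of Corollary \ref{CP}}

\subsubsection{The summands}\label{summands}
For $\FF$ saturated, let $p_\FF$ be the projector onto $\Phi_\FF$ with kernel $\Psi_\FF$. It is a natural endomorphism of $\TT$, so these projectors commute with each other by (1). For a $\lambda$-support $\sigma$, the sets
\[
\FF_\sigma^-:=\{Z:\mu(Z)<\mu(\sigma)\},\qquad\FF_\sigma:=\FF^-_\sigma\cup\sigma
\]
are saturated. Define $\TT_\sigma$ as the image of the projector $p_\sigma:=p_{\FF_\sigma}-p_{\FF_\sigma^-}$, that is,
\begin{equation}\label{def}
\TT_\sigma=\Phi_{\FF_\sigma}\cap\Psi_{\FF^-_\sigma}=(1-p_{\FF_\sigma^-})\Phi_\sigma .
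\end{equation}
The last expression and (1) give (b). If $\supp K$ contains no member of $\sigma$, then $\Phi_{\FF_\sigma}(K)=\Phi_{\FF^-_\sigma}(K)$ by (2). This gives (a).

Let $\tau\neq\sigma$ with $\mu(\tau)\ge\mu(\sigma)$. No member of $\sigma$ contains a member of $\tau$. By (a) and naturality, $p_\tau$ kills $\Phi_\sigma$, so $p_\tau p_\sigma=0$. Since the projectors commute, the sum of the $\TT_\sigma$ is direct. For each of the finitely many values $c$ of $\mu$, formula \eqref{def} gives
\[
\Phi_{\{\mu\le c\}}=\Phi_{\{\mu<c\}}+\sum_{\mu(\sigma)=c}\TT_\sigma.
\]
Induction on $c$ proves \eqref{De}.

Now let $\TT=\bigoplus\TT'_\sigma$ be any functorial decomposition satisfying (a) and (b), and let $\FF$ be saturated. By (b), $\bigoplus_{\sigma\subset\FF}\TT'_\sigma\subset\Phi_\FF$. By (a) and functoriality, the reverse inclusion holds, and $\bigoplus_{\sigma\not\subset\FF}\TT'_\sigma\subset\Psi_\FF$. The last inclusion is an equality by Theorem \ref{P}. Hence $\TT'_\sigma$ is given by \eqref{def}. This proves i).

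\subsubsection{Hard Lefschetz}\label{Hard}
The projectors commute with $\eta$ and $L$, by (1) and (4). They are self-adjoint by (3). So the isomorphisms, the duality and the positivity of subsection \ref{fibre} restrict to each summand. This proves ii).

\subsubsection{The range of the degrees}
We first show that, for a Hodge module $G$ whose support has dimension $\le d$,
\begin{equation}\label{amp}
\TT_\sigma^{i,*}(G)=0\quad\text{for } i>d-\nu(\sigma).
\end{equation}
If $d<\nu(\sigma)$, this follows from (a), since $\nu(Z)\le\dim Z$. Otherwise $i\ge1$, and we use induction on $d$. Formula \eqref{def} is local on $V$, so we may suppose $V$ affine. We may also suppose that $G$ has strict support. On this support, a multiple of $\eta$ is an effective Cartier divisor $D$. By ii), $\eta:\TT_\sigma^{i-2,*}(G)\to\TT_\sigma^{i,*}(G)$ is surjective. By Lemma \ref{div} it factors through $\TT_\sigma^{i-1,*}(G_D)$, which vanishes by induction. This proves \eqref{amp}.

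Now let $R:=\TT_\sigma^{i,j}(K)\neq0$. By ii) we may suppose $i\ge0$. Choose a closed set $Z$, minimal with $R\not\subset\Psi_Z(K)$. It is irreducible by (2). There is a morphism $\varphi:K\to G[m]$ which is non-zero on $R$, where $G[m]$ is a summand of $K^Z$ and $G$ is a Hodge module with strict support. By minimality this support is $Z$, and
\[
0\neq\varphi(R)\subset\TT_\sigma^{i+m,j}(G)\cap\Psi^\circ(G).
\]
By (a), $Z$ contains a member of $\sigma$. The inequality $\mu(\sigma)<\mu(Z)$ is excluded by (b), (2) and Proposition \ref{cru}. Hence $Z\in\sigma$, and \eqref{amp} gives
\[
i+m\le\dim Z-\nu(\sigma).
\]

It remains to see that $e_K(Z)\ge-\dim Z-m$. Suppose not. Take a smooth dense open subset $U\subset Z$ on which $K$ and $G$ have locally constant cohomology. Then $K|_U$ lies in perverse degrees $<-m$, so $\varphi|_U=0$. Therefore $\varphi$ factors through $K|_B$, where $B:=Z-U$. This complex has weights at most the weight of $K$, so $\varphi$ factors through $(G[m])_B$ by Lemma \ref{weight}. But $R\subset\Psi_B(K)$, so $\varphi(R)=0$, a contradiction. This proves the bound on $i$.

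Suppose that $V$ is a point. By (b), $\TT_\sigma(K)$ lies in a sum of images of spaces $\TT(G[m])$, where $G$ has strict support $Z$ with $\nd(Z)\le\nu(\sigma)$. Such a $G$ is a direct summand of the direct image of a Hodge module on a projective resolution of $Z$. On this resolution the cohomology class $\lambda^{\nu(\sigma)+1}$ vanishes (Lemma \ref{nd}). So it acts by zero on $H^*(X,G)$, which gives the bound on $j$.

\subsubsection{The case of a morphism}
In the situation of iv), we have $\nu(Z)=\dim g(Z)$, so equivalent subvarieties have the same image in $Y$. The converse holds because the fibre of $g$ over the generic point of any subvariety of $Y$ is connected.

Apply the decomposition theorem to $g$, and relative Hard Lefschetz to $h$. They show that the perverse filtration of $\lambda$ is the perverse Leray filtration. Hence, functorially in $K$,
\[
\TT^{i,j}(K)=\pH^j(Rh_*\pH^i(Rg_*K))\otimes\R.
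\]
The decomposition by strict supports $S\subset Y$ is functorial and satisfies (a).

To check (b), put $B:=g^{-1}(S)$ and embed $\pH^i(Rg_*K)_S[-i]$ in $Rg_*K$ by a splitting of the perverse filtration. By adjunction and Lemma \ref{weight}, this morphism factors through $Rg_*K_B$. Only the summands of $K_B$ whose support maps onto $S$ contribute to the part with strict support $S$. This gives (b), and iv) follows from the uniqueness in i). \qed

\subsection{Proof of Corollary \ref{forms}}
Take $K=\Q_X[n]$ and set $r:=2d-n-s$, of any sign. By Corollary \ref{CP} iii), $\TT^{i,*}_\sigma(K)=0$ for $|i|>r$.

Let $Z\in\sigma$ have dimension $p$. The class $1$ on a resolution of $Z$ is killed by $\lambda^{s+1}$, so it lies in $M_s$. Its Gysin image $[Z]$ therefore defines an element of $\Phi_Z(K)$ of bidegree $(n-2p+s,-s)$, killed by $L^{s+1}$. The summands $\TT_\tau$ with $\nu(\tau)<s$ vanish for $j=-s$, so this element lies in $\TT_\sigma(K)$.

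Let $z$ be a combination of such classes $[Z]$ of the same dimension $p$. Its image $\bar z\in\Gr^M_s$ is zero exactly when $\lambda^sz\in M_{-s-1}$. This is equivalent to $\lambda^sz\in\im\lambda^{s+1}$, because $\ke\lambda\cap M_{-s-1}=\ke\lambda\cap\im\lambda^{s+1}$.

If $p+d<n+s$, then $n-2p+s>r$ and $\bar z=0$. This is i). If $p=d$ and $r\ge0$, then $\bar z$ has bidegree $(-r,-s)$. It is primitive since $\TT_\sigma^{r+2,*}=0$. Now ii) follows from Lemma \ref{HR}, whose sign is the classical Hodge--Riemann sign $(-1)^{n-d}$ by Proposition \ref{orbit}. \qed

\section{Numerical dimension and vertical divisors}\label{num}

We recall a standard description of the numerical dimension.

\begin{lem}\label{nd}
Let $Z$ be a subvariety of a fibre of $f$, or of the K\"ahler manifold of subsection \ref{introK}. Let $Y$ be a connected compact K\"ahler manifold mapping onto $Z$. Then $\lambda^m=0$ in $H^*(Y,\R)$ if and only if $m>\nd(Z)$.
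\end{lem}

\begin{proof}
Pull-back by a surjection of compact K\"ahler manifolds is injective, so we may suppose that $Y$ is a resolution of $Z$, of dimension $d\geq m$. Let $\omega$ be a K\"ahler class on $Y$. The class $\lambda^m$ contains a closed positive current, so it vanishes exactly when $\int\lambda^m\omega^{d-m}=0$. Both $\omega$ and $\eta$ are nef and big on $Y$, and products of nef classes are monotone for the pseudo-effective order. Hence this condition is equivalent to $\int\lambda^m\eta^{d-m}=0$.
\end{proof}

It follows that $\nd$ is unchanged by surjective pull-back. It is also monotone under inclusion, since any $Z'\subset Z$ is the image of a K\"ahler manifold mapping to $Y$. Applying this to the components of general fibres gives the same two properties for $\mu$.

\begin{proof}[Proof of Lemma \ref{vert}]
We use the count of sections which proves Siu's inequality \cite[Theorem 2.2.15]{La}. Let $F$ be the generic fibre of $X\to f(X)$, and $d$ its dimension. Intersection numbers are computed on $F$. Choose a line bundle $A$ such that $A$ and $A+E$ are very ample on $F$. For $\alpha=t\lambda+\eta$, consider the inequality
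\begin{equation}\label{morse}
\alpha^d>dm\,(\alpha+mA)^{d-1}\cdot E,
\end{equation}
whose right side is zero if $E_F$ is empty. The left side is a polynomial in $t$ of degree $\nd(X)$, with positive leading coefficient. The right side has smaller degree, because the components of $E$ which meet $F$ have smaller numerical dimension. So \eqref{morse} holds for large $t$.

For such $t$, the class $t\lambda+\eta$ is a convex combination of rational $f$-ample classes $\alpha$ satisfying \eqref{morse}. It suffices to show that, for each of them, a multiple of $\alpha-mE$ is effective.

Take $k$ large and divisible. For $0\le l<km$, the line bundle $lE+kmA$ is globally generated on $F$. Multiplication by a general section gives
\[
h^0(E_F,k\alpha-lE)\le h^0(E_F,k(\alpha+mA)).
\]
By the exact sequences of restriction to $E_F$,
\begin{align*}
h^0(F,k(\alpha-mE))&\ge h^0(F,k\alpha)-km\,h^0(E_F,k(\alpha+mA))\\
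&=\frac{k^d}{d!}\bigl(\alpha^d-dm(\alpha+mA)^{d-1}\cdot E\bigr)+o(k^d)>0.
\end{align*}
Since $V$ is affine, a non-zero section on $F$ extends to $X$ after multiplication by a non-zero function on $f(X)$. Its zero scheme is the required divisor.
\end{proof}

\section{Polarizations}\label{hodge}

\subsection{Restriction to a divisor}
We prove Lemma \ref{div}. Let $i:D\to X$ be the inclusion of the support, $\omega_X$ the topological dualizing complex, and $\mathsf S:K\otimes K\to\omega_X$ the polarization. The class of $D$ in $H^2_D(X,\Q)$ defines a Gysin morphism $i^*\omega_X\to\omega_D[2]$, and the composite
\[
\omega_X\to i_*i^*\omega_X\to i_*\omega_D[2]\to\omega_X[2]
\]
is the product with $c_1(D)$. Composing $i^*\mathsf S$ with the Gysin morphism gives a pairing $\mathsf S'$ on $A:=i^*K[-1]$, with values in $\omega_D$. By construction, $\mathsf S(\cdot,c_1(D)\,\cdot)$ is obtained from $\mathsf S'$ through the restriction $K\to i_*A[1]$ and the trace $i_*\omega_D\to\omega_X$, up to the sign due to the shifts.

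We claim that $A$ is a mixed Hodge module of weights $\le w-1$, and that $\mathsf S'$ descends to a polarization of
\[
G_D:=\Gr^W_{w-1}A,
\]
up to a sign independent of $D$. Granting this, let $\rho_D$ be the restriction followed by the projection onto $G_D[1]$. Then ii) is the preceding identity. Part i) holds because $W_{w-2}A[1]$ has weights $<w$, so that $G_D[1]$ can serve as $K^D$ in Lemma \ref{weight}.

The claim is local, since a pairing is a morphism of perverse sheaves $A\to\D A$. Let $t$ be a local equation of $D$. Let $\psi K$ be the unipotent nearby cycles of $K$ along $t$, normalized to be perverse, and $N$ the logarithm of the monodromy. Since $K$ has strict support $X$, the morphism $\mathrm{can}$ is surjective and $\mathrm{var}$ is injective. Hence $A=\ke N\subset\psi K$.

The weight filtration of $\psi K$ is the monodromy filtration of $N$ centred at $w-1$. Thus $A\subset W_{w-1}\psi K$, and $G_D$ is the primitive part of $\Gr^W_{w-1}\psi K$.

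The pairing $\psi\mathsf S$ restricts to $\mathsf S'$ on $A$, up to a sign fixed by the conventions. Indeed, after the graph embedding $t$ is a coordinate on a manifold. Both pairings are then induced by $\mathsf S$ and the orientation of the hypersurface $t=0$, and specialization is compatible with tensor products. Finally, $W_{w-1}$ is orthogonal to $W_{w-2}$ for $\psi\mathsf S$. The induced pairing polarizes the primitive part of $\Gr^W_{w-1}\psi K$, by the definition of a polarized Hodge module \cite[\S5.2]{Sa1}. This proves the claim. \qed

\subsection{Hodge--Lefschetz modules}
A \emph{polarized Hodge--Lefschetz module} consists of the following data:
\begin{itemize}
\item a finite sum $H=\bigoplus H^k$ of real Hodge structures, with $H^k$ of weight $w+k$;
\item perfect pairings $Q$ of Hodge structures between $H^{-k}$ and $H^k$;
\item a convex cone $\KK$ of commuting self-adjoint operators of degree $2$ and type $(1,1)$.
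\end{itemize}
For all $A\in\KK$ and $k\ge0$, one requires that $A^k:H^{-k}\simeq H^k$, and that $\varepsilon_kQ(C\cdot,A^k\cdot)$ be symmetric and positive definite on $H^{-k}\cap\ke A^{k+1}$. Here the $\varepsilon_k=-\varepsilon_{k+2}$ are fixed signs. We need two known results.

\begin{prop}\label{orbit}
Let $H$ be a polarized Hodge--Lefschetz module.

i) Let $N$ lie in the closure of $\KK$, with $N+\KK\subset\KK$, and put $H^{i,j}:=\Gr^{M(N)}_{-j}H^{i+j}$. For $A\in\KK$ and $i,a\geq0$, we have $A^i:H^{-i,*}\simeq H^{i,*}$. The form $\varepsilon_{i+a}Q(Cx,N^aA^ix)$ is positive definite on $H^{-i,-a}\cap\ke A^{i+1}\cap\ke N^{a+1}$.

ii) If $A_0,\dots,A_k\in\KK$ and $x\in H^{-k}$ satisfy $A_0\cdots A_kx=0$, then we have $\varepsilon_kQ(Cx,A_1\cdots A_kx)\ge0$.
\end{prop}

Part ii) is in \cite[Theorem 4.4]{Cat}. Part i) is a translation of the theory of nilpotent orbits. After Tate twists, $H$ is a split mixed Hodge structure polarized by each element of $\KK$. So $(N,A)$ defines a nilpotent orbit in two variables \cite{CKS,Cat}. By \cite{CK}, the filtration by degrees is the monodromy filtration of $A$ relative to $M(N)$, which gives the isomorphism. The positivity is Schmid's theorem on the limit mixed Hodge structure \cite{Sch}, applied first to $N$, and then to $A$ on the primitive parts of $\Gr^{M(N)}H$. See \cite{AHL} for a direct approach.

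\subsection{Proof of Lemma \ref{HR}}
By Proposition \ref{orbit} i), with $N=\lambda$ and $A=\eta$, it suffices to show that the fibre of $\bigoplus\HH^k(K)$ along $S$ is a polarized Hodge--Lefschetz module for the cone of real $f$-ample classes.

For $f$-ample line bundles, the required properties are Saito's theorem \cite[Th\'eor\`eme 5.3.1]{Sa1}. The signs there depend only on $k$, the weight and $\dim S$. We pass to real classes by the induction of \cite{dCM1}, on the dimension of the support. The case of dimension zero is clear.

We may suppose that $V$ is affine and that $K$ has strict support $X$. Write a real $f$-ample class as $\theta=\sum c_\alpha D_\alpha$, with $c_\alpha>0$ and $D_\alpha$ effective $f$-ample Cartier divisors. Let $x$ have degree $-k\le-1$, with $\theta^kx=0$. Each $\rho_{D_\alpha}x$ is $\theta$-primitive of degree $-(k-1)$. By \eqref{adj},
\[
0=Q(Cx,\theta^kx)=\pm\sum c_\alpha\, Q(C\rho_{D_\alpha}x,\theta^{k-1}\rho_{D_\alpha}x).
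\]
By induction, the terms are values of definite forms of the same sign. Hence $\rho_{D_\alpha}x=0$, so $D_\alpha x=0$, and $x=0$ by Saito's theorem. Thus Hard Lefschetz holds on the whole convex cone of real $f$-ample classes. The positivity extends over this cone by continuity. \qed

\section{Compact K\"ahler manifolds}\label{kahler}

We prove Theorem \ref{K}. Manifolds are connected, compact and K\"ahler, and are given with a map to $X$. By classical Hodge theory and Proposition \ref{orbit}, Lemma \ref{HR} holds for $\TT(Y)$ and any K\"ahler class. Here $Q$ is induced by integration, and the sign in cohomological degree $k$ is $(-1)^{k(k-1)/2}$.

The argument follows section \ref{proof}. The new difficulty is that a big class need not be a combination of divisors.

\subsection{Functoriality}
Clearly $\Phi_B$ is stable under Gysin maps and cup products, and $\Psi_B=\Phi_B^\perp$. We check that $\Phi_B$ is stable under pull-backs.

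Let $g:Y'\to Y$ and $h:Y''\to Y$. The map $h^*g_*$ is induced by a class on $Y'\times Y''$ which vanishes outside $Y'\times_YY''$. Such a class is a sum of Gysin images of classes on resolutions of the components of this fibre product. This is \cite[Corollaire 8.2.8]{De}, which holds in the K\"ahler case by the mixed Hodge theory of \cite{Fu}. Hence $h^*g_*$ is a sum of composites of a pull-back, a cup product and a Gysin map from such a resolution. All these maps commute with $\lambda$, and the resolutions are supported in $B$ if $Y'$ is. This gives the stability.

By adjunction, $\Psi_B$ is also stable under the three operations. The arguments of \ref{summands} and \ref{Hard} now apply without change, once we know that $R:=\Phi_\FF\cap\Psi_\FF$ vanishes for $\FF$ saturated.

\subsection{The crucial case}
Suppose $R\ne0$. Let $d$ be the least dimension of a manifold on which $R$ is non-zero. Among all $Y$ of dimension $d$ and all non-zero $u\in R^{i,-a}(Y)$ with $a\ge0$ and $L^{a+1}u=0$, choose a pair with $i$ maximal.

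The image of $Y$ does not belong to $\FF$, and $u\in\Phi_B(Y)$ for a finite union $B$ of members of $\FF$. Pull-back by a modification $\pi$ is injective on $\TT$, since $\pi_*\pi^*=1$. So we may suppose that the inverse image of $B$ is a divisor $E=\sum E_l$ with smooth components. Then $\nd(E_l)<\nd(Y)$, and $u$ is a sum of Gysin images from the $E_l$.

By our choices, on every modification $Y'$ of $Y$ the class $u$ vanishes on all manifolds of smaller dimension, and is killed by $H^2(Y',\R)$. Hence $i\geq0$, and for every K\"ahler class $\theta$ on $Y'$ we have $u=\theta^ix_\theta$ with $x_\theta$ primitive.

Fix a K\"ahler class $\eta$ on $Y$. As in section \ref{proof}, it suffices to show that $x_\eta$ vanishes on each $E_l$, since this gives $\|x_\eta\|^2=0$. This is clear if $i=0$, so suppose $i\ge1$.

\subsubsection{Monotonicity of the norm}
With the Hodge--Riemann sign in degree $d-i-a$, set
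\[
\phi(\theta):=\pm Q(Cx_\theta,L^au),\qquad q_\theta(D):=\pm Q(Cx_\theta,L^a\theta^{i-1}Dx_\theta)
\]
for $D\in H^{1,1}(Y',\R)$. Differentiating $\theta^ix_\theta=u$ shows that the derivative of $\phi$ in the direction $D$ is $-i\,q_\theta(D)$.

If $D$ is the class of a prime divisor, the restriction of $x_\theta$ to a resolution of $D$ is primitive, and $q_\theta(D)$ is its squared norm. If $D$ is K\"ahler, then $D\theta^ix_\theta=Du=0$, and $q_\theta(D)\ge0$ by Proposition \ref{orbit} ii). Here that result is applied to the polarized Hodge--Lefschetz module
\[
H(Y'):=\TT^{*,-a}(Y')\cap\ke L^{a+1}.
\]
So $\phi$ is non-increasing in the direction of the sum of a K\"ahler class and an effective real divisor.

\begin{lem}\label{limit}
Let $\pi:Y'\to Y$ be a modification, $\theta$ a K\"ahler class on $Y$, and $A$ a K\"ahler class on $Y'$. Then $\phi(\pi^*\theta+tA)\to\phi(\theta)$ as $t\to0^+$.
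\end{lem}

\begin{proof}
Put $N:=\pi^*\theta$, $x:=\pi^*x_\theta$ and $x_t:=x_{N+tA}$. We have $H(Y')=\pi^*H(Y)\oplus\ke\pi_*$ as graded $\R[N]$-modules. Decompose both summands into graded Jordan blocks. Let $H^{p,j}$ be the part of degree $p+j$ of the sum of the blocks centred at degree $p$. This splits $M(N)$, and $\pi^*H(Y)\subset H^{0,*}$.

Since $A$ preserves $M(N)$, we can write $A=\sum_{s\le2}A_s$, with $A_s$ of bidegree $(s,2-s)$. By Proposition \ref{orbit} i), the commuting operators $A_2$ and $N$ satisfy Hard Lefschetz for the two gradings. So $N+A_2$ satisfies it for the total grading.

Let $g_t$ act by $t^{p/2}$ on $H^{p,*}$. Then
\[
g_t^{-1}(N+tA)g_t\longrightarrow N+A_2,\qquad g_tu=u,\qquad\pi_*g_t=\pi_*.
\]
From $Au=0$ we get $N^iA_2x=A_2u=0$. As $A_2x\in H^{2,-i}$, it follows that $A_2x=0$. Hence $(N+A_2)^ix=u$, and therefore $g_t^{-1}x_t\to x$. Thus $\pi_*x_t\to x_\theta$, and the projection formula concludes the proof.
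\end{proof}

Let $D$ be a big class on $Y$. On some modification, $\pi^*D$ is the sum of a K\"ahler class $A$ and an effective real divisor (see \cite{Bou}). For small $s>0$ and all $t>0$, monotonicity gives
\[
\phi(\pi^*(\eta+sD)+tA)\le\phi(\pi^*\eta+tA).
\]
By Lemma \ref{limit}, $\phi(\eta+sD)\le\phi(\eta)$. Differentiating at $s=0$, we obtain
\begin{equation}\label{big}
q_\eta(D)\ge0\quad\text{for every big class }D.
\end{equation}

\subsubsection{Vertical divisors}
We use two facts on the volume of $(1,1)$-classes. First, it is continuous, and positive exactly on the big cone \cite{Bou}. Second, at a big class $\beta$ its derivative in the direction $E$ is $d$ times the sum of the numerical restricted volumes of $\beta$ along the $E_l$. This is due to Witt Nystr\"om \cite{WN} and Vu \cite{Vu}. The restricted volume along $E_l$ is at most $\vol(\beta|_{E_l})$. It is therefore at most $\gamma^{d-1}\cdot E_l$ whenever $\gamma$ and $\gamma-\beta$ are K\"ahler.

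Choose $A$ such that $A$ and $A+E$ are K\"ahler on $Y$, and fix $m>0$. By the same comparison of degrees as in section \ref{num}, $\alpha:=t\lambda+\eta$ satisfies \eqref{morse} for large $t$. For $0\le s\le m$, as long as $\alpha-sE$ remains big, integrating the derivative gives
\[
\vol(\alpha-sE)\ge\alpha^d-dm(\alpha+mA)^{d-1}\cdot E>0.
\]
By continuity, $\alpha-mE$ is big. Now \eqref{big} and $q_\eta(\lambda)=0$ give
\[
m\sum_l\|x_\eta|_{E_l}\|^2=m\,q_\eta(E)\le q_\eta(\eta)
\]
for all $m$. Hence $x_\eta$ vanishes on every $E_l$, which completes the proof of Theorem \ref{K}. \qed

\begin{thebibliography}{dCM2}
\bibitem[AHL]{AHL} O. Amini, J. Huh, M. Larson, \emph{A decomposition theorem for Lefschetz modules}, arXiv:2511.02026.
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bo]{Bo} M. Bondarko, \emph{Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
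\bibitem[Bou]{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem[Cat]{Cat} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008), arXiv:0707.1352.
\bibitem[CK]{CK} E. Cattani, A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).
\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[dCM1]{dCM1} M. de Cataldo, L. Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem[dCM2]{dCM2} M. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
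\bibitem[ELY]{ELY} F. El Zein, D. T. L\^e, X. Ye, \emph{Decomposition, purity and fibrations by normal crossing divisors}, arXiv preprint, November 2018.
\bibitem[Fu]{Fu} A. Fujiki, \emph{Duality of mixed Hodge structures of algebraic varieties}, Publ. RIMS 16 (1980).
\bibitem[Hu]{Hu} J. Hu, \emph{On the kernels of Lefschetz operators}, arXiv:2610.12091.
\bibitem[HX]{HX} J. Hu, J. Xiao, \emph{Numerical characterization of the hard Lefschetz classes of dimension two, I}, arXiv:2309.05008.
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[LZ]{LZ} E. Li, W. Zheng, \emph{Hodge--Riemann relations for nef bundles}, arXiv:2610.37650.
\bibitem[Mo1]{Mo1} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
\bibitem[Mo2]{Mo2} T. Mochizuki, \emph{$L^2$-complexes and twistor complexes of tame harmonic bundles}, arXiv:2204.10443.
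\bibitem[Sa1]{Sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem[Sa2]{Sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Vu]{Vu} D.-V. Vu, \emph{Derivative of volumes of big cohomology classes}, arXiv:2307.15909.
\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes}, J. Differential Geom. 128 (2024).
\end{thebibliography}

\end{document}
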